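\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\res}{\llcorner}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Densities and integrality for $p$-harmonic maps to $S^1$]{$p$-Harmonic Maps to $S^1$: Optimal Densities and Integrality of the Min-Max Varifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stern proved that, as $p\uparrow2$, the normalized energies of stationary $p$-harmonic maps $M^n\to S^1$ concentrate on a stationary rectifiable $(n-2)$-varifold $V$ of density at least $2\pi$. He expected $\frac1{2\pi}V$ to be integral. We show that for every $n\geq3$ the set of possible densities is exactly $\{2\pi\}\cup[4\pi,\infty)$, and that each value occurs on the round sphere. Thus integrality fails in general. We then bound the defect from integrality in terms of $\int|du|^p\log|du|$, and deduce that integrality holds for min-max maps: on every closed oriented manifold of dimension $n\geq 3$, the energy of a suitable sequence of min-max maps converges to $2\pi$ times a nonzero stationary integral varifold, with no diffuse part.
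\end{abstract}

\maketitle

\section{Introduction}

Hardt and Lin \cite{HL} showed that the normalized energy $(2-p)|du|^p$ of $p$-energy minimizing maps from a planar domain to $S^1$ converges, as $p\uparrow2$, to a sum of Dirac masses of weight $2\pi$. Stern \cite{St} took up the same question for critical points in all dimensions. Let $M^n$ be a closed oriented Riemannian manifold, let $p_i\uparrow 2$, and let $u_i\in W^{1,p_i}(M,S^1)$ be stationary $p_i$-harmonic maps with
\begin{equation}\label{bound}
\sup_i\,(2-p_i)\int_M|du_i|^{p_i}<\infty .
\end{equation}
The main theorem of \cite{St} states that, along a subsequence,
\begin{equation}\label{limit}
(2-p_i)|du_i|^{p_i}dv_g\rightharpoonup\|V\|+|\bar h|^2dv_g,\qquad \Sing(u_i)\to\spt V .
\end{equation}
Here $\bar h$ is a harmonic one-form, and $V$ is a stationary rectifiable $(n-2)$-varifold whose density $\theta$ is at least $2\pi$ on its support. Stern proved that $\theta\in2\pi\mathbb N$ when $n=2$, and expected the same in higher dimensions. He also constructed nontrivial sequences satisfying \eqref{bound} by a min-max method. A principal motivation for the integrality question is to obtain stationary \emph{integral} varifolds of codimension two from constructions of this kind.

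For minimizers, integrality holds in all dimensions, by unpublished work of Hardt and Lin and by the $\Gamma$-convergence theorem of Caselli, Freguglia and Picenni \cite{CFP}. For general critical points, the closest results concern two related energies and are due to Pigati and Stern. They proved integrality for the self-dual abelian Higgs energy \cite{PS1}. For the Ginzburg--Landau energy they showed in \cite{PS2} that the normalized density lies in $\{1\}\cup[2,\infty)$. They realized all these values on a Euclidean ball by rescaling the helical solutions of D\'avila, del Pino, Medina and Rodiac \cite{DDMR}.

Our first result replaces the bound $\theta\geq2\pi$ by the exact range of the density, and answers Stern's question in the negative.

\begin{thm}\label{main1}
Let $n\geq3$.
\begin{enumerate}
\item[(i)] In the setting of \eqref{bound}--\eqref{limit}, we have $\theta(x)\in\{2\pi\}\cup[4\pi,\infty)$ for $\|V\|$-almost every $x$.
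\item[(ii)] For every $\theta\in\{2\pi\}\cup[4\pi,\infty)$ there are stationary $p$-harmonic maps $u_p$ from the round sphere $S^n$ to $S^1$ such that, as $p\uparrow2$,
$$(2-p)|du_p|^pdv\rightharpoonup\theta\,\cH^{n-2}\res S^{n-2},$$
where $S^{n-2}\subset S^n$ is a great sphere.
\end{enumerate}
\end{thm}

Next, we show that the failure of integrality is detected by the \emph{entropy}
$$\cS_p(u):=\int_M|du|^p\log|du|,$$
which is the derivative of the $p$-energy with respect to $p$.

\begin{thm}\label{main2}
In the setting of \eqref{bound}--\eqref{limit}, with $n\geq3$,
$$\limsup_{i\to\infty}\,(2-p_i)^2\cS_{p_i}(u_i)+\frac14\int_{\spt V}\dist(\theta,2\pi\Z)\,d\cH^{n-2}\leq\|V\|(M).$$
\end{thm}

Finally, we use this inequality to prove integrality for the min-max construction of \cite{St}, which is recalled in Section \ref{secmm}.

\begin{thm}\label{main3}
On every closed oriented Riemannian manifold $M^n$ with $n\geq3$, there are exponents $p_i\uparrow2$ and min-max stationary $p_i$-harmonic maps $u_i:M\to S^1$ such that
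$$(2-p_i)|du_i|^{p_i}dv_g\rightharpoonup2\pi\|W\|,$$
where $W$ is a nonzero stationary integral $(n-2)$-varifold.
\end{thm}

In particular, these maps give another proof of Almgren's existence theorem \cite{Alm} in codimension two; a proof by the abelian Higgs energy is in \cite{PS1}. We know of no counterpart to Theorems \ref{main2} and \ref{main3} in the Ginzburg--Landau literature. We do not claim integrality for every sequence of min-max maps, and we do not decide whether a Morse index bound alone implies it.

The idea behind Theorem \ref{main3} is as follows. The min-max value $c(p)$ is comparable to $(2-p)^{-1}$, so $c'(p)\geq(1-o(1))c(p)/(2-p)$ along some sequence of exponents. We find min-max maps whose entropy is at least $c'(p)$. Theorem \ref{main2} then leaves no room for either a diffuse part or a non-integer density. Differentiating a min-max value in a parameter is Struwe's monotonicity trick \cite{Str}, which gives \emph{upper} entropy bounds in works such as \cite{Lamm,Riv}. Here we need a lower bound.

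Computing the density from the degrees of clusters of vortices in a generic two-dimensional slice follows the strategy of \cite{PS2}. The helical shape of our examples comes from \cite{DDMR,PS2}, although we construct them by equivariant minimization.

\subsection{Outline of the Paper}
Section \ref{secprel} collects estimates from \cite{St} and derives a pointwise gradient bound. Section \ref{secflat} describes how energy is distributed across scales when it concentrates on a plane. Theorems \ref{main1}(i) and \ref{main2} are proved in Section \ref{secent}, Theorem \ref{main1}(ii) in Section \ref{secex}, and Theorem \ref{main3} in Section \ref{secmm}. Two auxiliary estimates are proved in the appendix.

\section{Preliminaries: Gradient Bounds and Limit Measures}\label{secprel}

\subsection{Known Estimates}
Throughout, $n\geq3$, $m:=n-2$, $p\in[\frac32,2)$ and $\e:=2-p$. The volume of the unit ball in $\R^m$ is $\omega_m$. For $u\in W^{1,p}(M,S^1)$ we put $ju:=u^1du^2-u^2du^1$, so that $|ju|=|du|$, and
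$$\mu_u:=\e|du|^pdv_g,\qquad\Theta_u(x,r):=\frac{\mu_u(B_r(x))}{\omega_mr^{m+\e}} .$$
Let $\nu$ be the unit vector dual to $ju/|ju|$. The map $u$ is \emph{stationary $p$-harmonic} if $\dv(|ju|^{-\e}ju)=0$ and
\begin{equation}\label{stat}
\int\big(\dv X-p\langle\nabla_\nu X,\nu\rangle\big)\,d\mu_u=0
\end{equation}
for all compactly supported vector fields $X$. Such a map is $C^1$ off a closed set $\Sing(u)$. We write $d_u:=\min\{1,\dist(\cdot,\Sing(u))\}$.

We use the following facts, numbered as in the arXiv version of \cite{St}. The constants depend on $n$ and on local bounds for the geometry, but not on $p$.
\begin{enumerate}
\item[(F1)] The function $e^{Cr^2}\Theta_u(x,r)$ is nondecreasing in $r$ \cite[Lemma 2.5]{St}.
\item[(F2)] If $x\in\Sing(u)$, then $\lim_{r\to0}\Theta_u(x,r)\geq2\pi-o(1)$, where $o(1)$ depends only on $n$ and $p$ and tends to $0$ as $p\to2$ \cite[Proposition 3.1]{St}.
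\item[(F3)] If $B_{2r}(x)$ misses $\Sing(u)$, then $u=e^{i\varphi}$ there with $\varphi$ $p$-harmonic, and $\sup_{B_r(x)}|du|^p\leq C\fint_{B_{2r}(x)}|du|^p$ \cite[Corollary 2.3]{St}.
\item[(F4)] If $\mu_u(B_3(x))\leq\Lambda$, then $\|d(ju)\|_{W^{-1,5/4}(B_1(x))}\leq C(\Lambda)$ \cite[Corollary 3.6]{St}.
\end{enumerate}
By the usual absorption argument, (F3) also gives $\sup_{B_r}|du|\leq C\fint_{B_{2r}}|du|$. Moreover, the regularized $p$-Laplace equation has the form $\Delta\varphi=\e\langle a,\nabla^2\varphi\rangle$ with $|a|\leq1$. For small $\e$, the Calder\'on--Zygmund estimate in $L^{2n}$ therefore gives a uniform interior $C^{1/2}$ bound for $ju$ in terms of $\sup|du|$, on balls that miss $\Sing(u)$.

\begin{lem}\label{grad}
Let $u$ be stationary $p$-harmonic on $B_4(x)$, with $\mu_u(B_4(x))\leq\Lambda$. Then, with $C=C(\Lambda)$,
\begin{equation}\label{pw}
|du|(x)\leq C\big(d_u(x)^{-1}+\e^{-1/p}d_u(x)^{-1/4}\big).
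\end{equation}
In particular $|du|(x)\leq C/d_u(x)$ if $d_u(x)\leq\e$. Moreover, $\fint_{B_r(x)}|du|^{5/4}\leq Cr^{-5/4}$ for $r\leq\e/4$.
\end{lem}

\begin{proof}
Set $H(r):=r^{1-n}\int_{B_r(x)}|du|$. Fix $r\leq1$ and rescale $B_r(x)$ to unit size. By (F1), the rescaled map satisfies $\mu_u(B_3)\leq C$. Since $|s-s^{1-\e}|\leq C\e(1+s^{6/5})$ for $s\geq0$, we have
$$\int_{B_1}\big|ju-|ju|^{-\e}ju\big|^{5/4}\leq C\e^{5/4}\int_{B_1}(1+|du|^p)\leq C .$$
Hence $d^*ju$ is bounded in $W^{-1,5/4}(B_1)$, and so is $d(ju)$ by (F4). By elliptic theory, $ju=\beta+h$ on $B_{1/2}$, where $\|\beta\|_{L^{5/4}}\leq C$ and $h$ is annihilated by the Hodge Laplacian. Thus $\sup_{B_{1/4}}|h|\leq C(H(r)+1)$, and
$$H(\sigma r)\leq C\sigma H(r)+C\sigma^{1-n}\qquad(\sigma\leq\tfrac14).$$
Fix $\sigma$ with $C\sigma\leq\sigma^{3/4}$ and iterate. As $H(1)\leq C\e^{-1/p}$, we get $H(r)\leq C(1+\e^{-1/p}r^{3/4})$. The $L^1$ form of (F3) now gives \eqref{pw}. For $r\leq\e$ we have $H(r)\leq C$, and the last assertion follows from the decomposition $ju=\beta+h$ at scale $4r$.
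\end{proof}

\subsection{Admissible Sequences}
We need a local version of \eqref{limit}. An \emph{admissible sequence} on a manifold $\Omega$ consists of exponents $p_i\to2$, metrics $g_i\to g$ in $C^\infty_{loc}$, and maps $u_i$ that are stationary $p_i$-harmonic for $g_i$ on open sets exhausting $\Omega$. We require that $\mu_i:=\mu_{u_i}$ converge to a Radon measure $\mu$, and that $\Sing(u_i)$ converge locally in the Hausdorff sense to a closed set $\Sigma$. If the $\mu_i$ are locally bounded, these two conditions hold along a subsequence. We abbreviate $\e_i:=2-p_i$ and $d_i:=d_{u_i}$.

\begin{lem}\label{adm}
For an admissible sequence, the density $\theta(x):=\lim_{r\to0}\mu(B_r(x))/\omega_mr^m$ exists and is finite at every point. It is at least $2\pi$ on $\Sigma$ and vanishes off $\Sigma$. The set $\Sigma$ is $m$-rectifiable, and $\mu\res\Sigma=\theta\,\cH^m\res\Sigma$. At $\cH^m$-almost every $x\in\Sigma$, the blow-ups of $\mu$ converge to $\theta(x)\cH^m\res T_x\Sigma$.
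\end{lem}

\begin{proof}
Passing to the limit in (F1) and (F2) gives the existence of $\theta$ and the bound on $\Sigma$. By (F3), $\mu$ has locally bounded density with respect to volume on $\Omega\setminus\Sigma$, so $\theta=0$ there. Hence $\Sigma$ has locally finite $\cH^m$ measure, and $\mu\res(\Omega\setminus\Sigma)$ has zero $m$-density at $\cH^m$-almost every point of $\Sigma$. The remaining statements follow from Preiss's theorem \cite{Pr}: a Radon measure whose $m$-density exists and is positive and finite almost everywhere is $m$-rectifiable.
\end{proof}

In the setting of \eqref{limit}, we have $\Sigma=\spt V$ and $\mu\res\Sigma=\|V\|$.

\section{Concentration on a Plane}\label{secflat}

Write points of $\R^n=\R^m\times\R^2$ as $(y,z)$, and let $P:=\R^m\times\{0\}$. Balls in the two factors are denoted by $B^m_r$ and $D_r$. A \emph{flat sequence of density $\theta>0$} is an admissible sequence on $\R^n$ for which $g$ is Euclidean and $\mu=\theta\cH^m\res P$. By Lemma \ref{adm}, we then have $\Sigma=P$ and $\theta\geq2\pi$. Put
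$$\Phi_t(\theta):=e^{-t}\Big(\theta-\tfrac12\min\{t,1\}\dist(\theta,2\pi\Z)\Big).$$
This section is devoted to the following result.

\begin{prop}\label{flat}
For a flat sequence of density $\theta$, we have $\theta\in\{2\pi\}\cup[4\pi,\infty)$. Moreover, for every $t>0$,
\begin{equation}\label{flattail}
\limsup_{i\to\infty}\mu_i\big((B^m_1\times D_1)\cap\{d_i<e^{-t/\e_i}\}\big)\leq\omega_m\Phi_t(\theta).
\end{equation}
\end{prop}

Fix a flat sequence. Lengths and volumes for $g_i$ agree with the Euclidean ones up to factors $1+o(1)$, which will play no role. Let $\nu'$ be the $\R^m$-component of $\nu$.

\subsection{Good Slices}
For $y\in\R^m$ and $r>0$, define the normalized slab measure
$$\sigma_i^{y,r}:=(\omega_mr^m)^{-1}\,\mu_i\res(B^m_r(y)\times D_1).$$
Fix a cutoff $\chi\in C_c^\infty(D_2,[0,1])$ equal to $1$ on $D_1$. Let $w_i(y)\,dy$ be the projection of $\chi(z)\mu_i$ to $\R^m$.

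\begin{lem}\label{good}
We have $w_i\to\theta$ in $L^1_{loc}$. There are $\eta_i\to0$ and sets $G_i\subset B^m_1$ with $|B^m_1\setminus G_i|\to0$ such that, for all $y\in G_i$ and $0<r\leq1$,
\begin{equation}\label{goodeq}
\big|\sigma_i^{y,r}(\R^n)-\theta\big|+\sigma_i^{y,r}(\{|z|>\eta_i\})+\int|\nu'|^2d\sigma_i^{y,r}\leq\eta_i .
\end{equation}
\end{lem}

\begin{proof}
Test \eqref{stat} with $X=\phi\cdot(0,z)$, where $\phi\in C_c^\infty(\R^n)$. The terms containing $d\phi$ carry a factor $|z|$ and vanish in the limit. Hence $\int\phi|\nu'|^2d\mu_i\to0$.

Now test with $X=\chi(z)\phi(y)e_a$ for $a\leq m$. This gives $\nabla w_i=\dv A_i+b_i$, with $A_i,b_i\to0$ in $L^1_{loc}(\R^m)$. We conclude as in Allard's strong constancy lemma \cite{All}. For a cutoff $\psi(y)$, write $\psi w_i=\Delta^{-1}\dv\nabla(\psi w_i)$. The result is the sum of $\Delta^{-1}\dv\dv(\psi A_i)$ and of $\Delta^{-1}\dv$ applied to a sequence bounded in $L^1$ with fixed compact support. The first term tends to zero in distributions, and also in measure by the weak $(1,1)$ inequality. The second term is precompact in $L^1_{loc}$. Since $w_i\rightharpoonup\theta$, it follows that $w_i\to\theta$ locally in measure. As $w_i\geq0$ and the integrals converge, the convergence holds in $L^1_{loc}$.

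Let $k_i$ be the sum of $|w_i-\theta|$ and the density of the projection of $(|\nu'|^2+2\cdot\mathbf 1_{\{|z|>\eta_i\}})\chi\mu_i$. If $\eta_i\to0$ slowly enough, then $\|k_i\|_{L^1(B^m_2)}\leq\eta_i^2$. Let $G_i$ be the set where all averages of $k_i$ over balls of radius at most $1$ are at most $\eta_i$, and apply the maximal inequality.
\end{proof}

\subsection{Blowing Up Along a Good Slice}
Fix points $y_i\in G_i$. We say that a sequence of radii $r_i\to0$ has \emph{level} $t$ if $\e_i\log(1/r_i)\to t$, that is, if $r_i^{\e_i}\to e^{-t}$.

\begin{lem}\label{zoom}
Let $z_i\to0$, let $r_i\to0$ have level $t\in[0,\infty)$, and put $\tilde u_i(x):=u_i((y_i,z_i)+r_ix)$. A subsequence of $\tilde u_i$ is admissible on $\R^n$, and its limit singular set is $\R^m\times Z$ for a finite set $Z$.

If $t>0$ and $Z=\{0\}$, this subsequence is flat. Along a further subsequence, $j\tilde u_i\to\kappa\,d\vartheta$ locally uniformly on $\R^n\setminus P$, where $\kappa\in\Z$ and $\vartheta=\arg z$.
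\end{lem}

\begin{proof}
By \eqref{goodeq}, the rescaled energy measures satisfy
$$\tilde\mu_i(B_R^m\times D_R)\leq(e^t\theta+o(1))\,\omega_mR^m,\qquad\int_{B_R^m\times D_R}|\nu'|^2d\tilde\mu_i\to0$$
for each $R$. Testing \eqref{stat} with $\phi e_a$ for $a\leq m$ shows that a limit $\tilde\mu$ is invariant under translations along $P$. So $\tilde\mu=\cH^m\times\lambda$ for a finite measure $\lambda$ on $\R^2$. By Lemma \ref{adm}, the limit singular set is $\R^m\times Z$, where $Z$ is the set of atoms of $\lambda$, and each atom has mass at least $2\pi$.

Suppose that $t>0$ and $Z=\{0\}$. Then $r_i/\e_i\to0$. By Lemma \ref{grad}, on compact sets we have $|d\tilde u_i|\leq C/\dist(\cdot,\Sing(\tilde u_i))$ for large $i$, with $C$ independent of the compact set. The same lemma bounds $d\tilde u_i$ in $L^{5/4}_{loc}$. In particular $\tilde\mu$ is supported on $P$, so the sequence is flat.

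By the $C^{1/2}$ bound, a subsequence of $j\tilde u_i$ converges locally uniformly off $P$, and hence in $L^1_{loc}(\R^n)$, to a form $\alpha$ with $|\alpha|\leq C/|z|$. This form is closed off $P$, with period $2\pi\kappa\in2\pi\Z$. The divergence-free forms $|j\tilde u_i|^{-\e_i}j\tilde u_i$ also converge to $\alpha$ in $L^1_{loc}$, so $\dv\alpha=0$ on all of $\R^n$. Write $\alpha-\kappa\,d\vartheta=d\varphi$ off $P$. Since $P$ has codimension two, $\varphi\in W^{1,1}_{loc}(\R^n)$, and $\varphi$ is harmonic on $\R^n$. The bound $|d\varphi|\leq C/|z|$ and the mean value property on large balls give $d\varphi=0$.
\end{proof}

\subsection{The Energy of a Slice}

\begin{lem}\label{slice}
Let $y_i\in G_i$ and $T>0$. Along a subsequence, there are a piecewise constant function $N:[0,T]\to\Z$ and a nonincreasing Lipschitz function $f:[0,T]\to[2\pi,\theta]$ such that
\begin{equation}\label{ode}
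f(0)=\theta,\qquad f'=f-2\pi N\quad\text{almost everywhere},
\end{equation}
and such that, for $t\in(0,T)$ and $r_i:=e^{-t/\e_i}$,
\begin{equation}\label{slicetail}
\limsup_{i\to\infty}\sigma_i^{y_i,r_i}(\{d_i<r_i\})\leq e^{-t}f(t).
\end{equation}
If $\theta<4\pi$, then $N$ is constant and is a perfect square.
\end{lem}

\begin{proof}
\emph{Step 1: locating the singular set.} Put $a_i:=e^{-T/\e_i}$ and $\bar d_i(z):=d_i(y_i,z)$. Note that $\bar d_i\to|z|$ uniformly on $D_{1/2}$. We claim that, for large $i$, every $z\in D_{1/2}$ with $\bar d_i(z)\geq a_i$ admits $z'\in D_{1/2}$ with
$$|z-z'|\leq2\bar d_i(z),\qquad\bar d_i(z')\leq\tfrac12\bar d_i(z).$$
Suppose that $z_i$ are counterexamples, and let $s_i:=\bar d_i(z_i)$. If $s_i$ stays away from zero, then $z'=0$ works. Otherwise, along a subsequence, $z_i\to0$ and $s_i\to0$ with level at most $T$. In Lemma \ref{zoom}, applied at scale $s_i$, the set $\R^m\times Z$ has distance $1$ from the origin. So $Z$ contains a unit vector $\zeta$, and $z'=z_i+s_i\zeta$ works. This proves the claim.

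By iteration, each $z\in D_{1/2}$ lies within $4\bar d_i(z)$ of the set $\{z'\in D_{1/2}:\bar d_i(z')\leq a_i\}$. Let $z_{i,1},\dots,z_{i,k}$ be a maximal $5a_i$-separated subset of this set. The balls $B_{2a_i}(y_i,z_{i,j})$ are disjoint. By (F1) and (F2), each has $\mu_i$-measure at least $ce^{-T}a_i^m$. So \eqref{goodeq} bounds $k$, and we may assume that $k\geq1$ is constant. With $\rho_i(z):=\min_j|z-z_{i,j}|$, we have
\begin{equation}\label{comp}
\bar d_i\leq\rho_i+a_i,\qquad\rho_i\leq4\bar d_i+5a_i\qquad\text{on }D_{1/2}.
\end{equation}

\emph{Step 2: clusters.} Passing to a subsequence, assume that
$$t_{jl}:=\lim_{i\to\infty}\e_i\log\frac1{|z_{i,j}-z_{i,l}|}\in[0,T]$$
exists for $j\neq l$, and set $t_{jj}:=\infty$. Let $J$ be one of the intervals into which the numbers $t_{jl}$ divide $(0,T)$. For $t\in J$, the condition $t_{jl}>t$ is an equivalence relation on the indices, which depends only on $J$. We call its classes \emph{clusters}. Let $I_J$ be a set containing one index from each cluster.

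By \eqref{comp}, any blow-up centered at $(y_i,z_{i,j})$, at radii of level $t\in J$, has $Z=\{0\}$. It is therefore flat, by Lemma \ref{zoom}. The degree of $u_i(y_i,\cdot)$ on the circle of such a radius about $z_{i,j}$ is bounded, by Lemma \ref{grad}. By homotopy invariance, for large $i$ it does not depend on the radius, as long as the level ranges over a compact subset of $J$. We may thus assume that it equals a constant $\kappa_{j,J}$. Define
$$N:=\sum_{j\in I_J}\kappa_{j,J}^2\qquad\text{on }J.$$
Lemma \ref{zoom} and an argument by contradiction show that, for $[t_1,t_2]\subset J$,
\begin{equation}\label{neck}
|z-z_{i,j}|\,|du_i(y,z)|\to|\kappa_{j,J}|
\end{equation}
uniformly on the region where $e^{-t_2/\e_i}\leq|z-z_{i,j}|\leq e^{-t_1/\e_i}$ and $|y-y_i|\leq|z-z_{i,j}|$.

By (F1) and Helly's theorem, we may also assume that $\Theta_{u_i}((y_i,z_{i,j}),e^{-t/\e_i})$ converges for every $t\in(0,T)$. The limit $\theta_j(t)$ is nonincreasing in $t$. For $t\in J$ it is the density of a flat blow-up, so $\theta_j(t)\geq2\pi$.

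\emph{Step 3: the energy outside the clusters.} Fix $t\in(0,T)$, and write $r_i=e^{-t/\e_i}$ and $\sigma_i=\sigma_i^{y_i,r_i}$. We claim that
\begin{equation}\label{outer}
\sigma_i(\{\rho_i>10r_i\})\to2\pi\int_0^tN(s)e^{-s}ds .
\end{equation}
Let $\mathcal E$ consist of $0$, $t$ and the numbers $t_{jl}<t$, and fix a small $\tau>0$. For each component $(t_1-\tau,t_2+\tau)$ of $(0,t)\setminus\mathcal E$, contained in an interval $J$, and for each $j\in I_J$, consider the annulus
$$e^{-t_2/\e_i}<|z-z_{i,j}|<e^{-t_1/\e_i}.$$
For large $i$ these annuli are disjoint. By \eqref{neck} and integration in polar coordinates, the $\sigma_i$-measure of the region over such an annulus tends to $2\pi\kappa_{j,J}^2(e^{-t_1}-e^{-t_2})$.

It remains to estimate the rest of $\{\rho_i>10r_i\}$. By \eqref{goodeq}, we may discard the region $|z|>\eta_i$. At the remaining points, $\e_i\log(1/\rho_i)$ lies within $2\tau$ of $\mathcal E$. Also $d_i\geq\rho_i/8$ there, by \eqref{comp} and $|y-y_i|<r_i$. So \eqref{pw} gives
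$$\e_i|du_i|^{p_i}\leq C\e_i\rho_i^{-p_i}+C\rho_i^{-1/2}.$$
Now $\int_{D_{\eta_i}}\rho_i^{-1/2}dz\to0$, and $\int_{\{a<\rho_i<b\}}\e_i\rho_i^{-p_i}dz\leq2\pi k(b^{\e_i}-a^{\e_i})$. The remaining points therefore contribute at most $C\tau+o(1)$. Letting $\tau\to0$ proves \eqref{outer}.

\emph{Step 4: conclusion.} Define
$$f(t):=e^t\Big(\theta-2\pi\int_0^tN(s)e^{-s}ds\Big).$$
This function satisfies \eqref{ode}. By \eqref{goodeq} and \eqref{outer}, $\sigma_i(\{\rho_i\leq10r_i\})\to e^{-t}f(t)$. In the slab, \eqref{comp} gives $\{d_i<r_i\}\subset\{\rho_i\leq10r_i\}$ for large $i$, so \eqref{slicetail} follows.

For $t\in J$ we can also compute the limit of $\sigma_i(\{\rho_i\leq10r_i\})$ from the flat blow-ups at scale $r_i$. Since $r_i^{\e_i}=e^{-t}$, we obtain
$$f(t)=\sum_{j\in I_J}\theta_j(t)\geq2\pi\,\#I_J .$$
Thus $f$ is nonincreasing on each $J$. Being continuous, it is nonincreasing on $[0,T]$, with values in $[2\pi,\theta]$. If $\theta<4\pi$, there is only one cluster at each level. Then no $t_{jl}$ lies in $(0,T)$, and $N$ is the square of a single degree.
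\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
Suppose that $\theta<4\pi$. For each $T$, Lemma \ref{slice} gives an integer $\kappa$ such that $f(T)=e^T\theta-2\pi\kappa^2(e^T-1)$ lies in $[0,\theta]$. That is,
$$\theta\leq2\pi\kappa^2\leq\frac{\theta}{1-e^{-T}} .$$
Letting $T\to\infty$ shows that $\theta/2\pi$ is a perfect square. Hence $\theta=2\pi$.

Now let $\theta$ be arbitrary, let $\Delta:=\dist(\theta,2\pi\Z)$, and take $T>t$. If $\theta-f(t)<\Delta/2$, then $f'=-|f-2\pi N|\leq-\Delta/2$ almost everywhere on $[0,t]$. In either case $e^{-t}f(t)\leq\Phi_t(\theta)$. The points $y_i\in G_i$ were arbitrary, and the argument applies to every subsequence. So, with $r_i=e^{-t/\e_i}$,
$$\limsup_{i\to\infty}\,\sup_{y\in G_i}\sigma_i^{y,r_i}(\{d_i<r_i\})\leq\Phi_t(\theta).$$
Integrate over $y\in B_1^m$ and use Fubini's theorem. The set $B_1^m\setminus G_i$ and the boundary layer of width $r_i$ contribute $o(1)$, because $w_i$ converges in $L^1_{loc}$. This gives \eqref{flattail}.
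\end{proof}

\section{The Density Gap and the Entropy Inequality}\label{secent}

\subsection{Proof of Theorem \ref{main1}(i)}
The following local statement contains Theorem \ref{main1}(i).

\begin{prop}\label{local}
For an admissible sequence on $\Omega$, we have $\theta\in\{2\pi\}\cup[4\pi,\infty)$ at $\cH^m$-almost every point of $\Sigma$. For every compact $A\subset\Omega$ and every $t>0$,
$$\limsup_{i\to\infty}\mu_i\big(A\cap\{d_i<e^{-t/\e_i}\}\big)\leq\int_{A\cap\Sigma}\Phi_t(\theta)\,d\cH^m .$$
\end{prop}

\begin{proof}
Pass to a subsequence that realizes the upper limit and along which $\mu_i\res\{d_i<e^{-t/\e_i}\}$ converges. The limit $\lambda$ is supported in $\Sigma$ and is at most $\mu$. Hence $\lambda=\theta_\lambda\cH^m\res\Sigma$ for some function $\theta_\lambda$. At $\cH^m$-almost every $x\in\Sigma$, the blow-ups of $\mu$ and $\lambda$ converge to $\theta(x)\cH^m\res T_x\Sigma$ and $\theta_\lambda(x)\cH^m\res T_x\Sigma$.

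Fix such an $x$, and rescale $u_i$ in normal coordinates at $x$ by radii $s_i\to0$. If $s_i\to0$ slowly enough, then $s_i^{\e_i}\to1$ and both rescaled sequences of measures converge to these limits. The rescaled maps form a flat sequence of density $\theta(x)$, so Proposition \ref{flat} gives the first assertion. For any $t'<t$ and large $i$, the rescaled set $\{d_i<e^{-t/\e_i}\}$ lies within distance $e^{-t'/\e_i}$ of the rescaled singular set. So \eqref{flattail} gives $\theta_\lambda(x)\leq\Phi_{t'}(\theta(x))$. Letting $t'\uparrow t$ proves the second assertion.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
We will integrate Proposition \ref{local} in $t$, and for this we need a uniform bound at large $t$.

\begin{lem}\label{tail}
In the setting of \eqref{bound}, there are $C,c>0$ such that, for all large $i$,
$$\mu_i(\{d_i<e^{-t/\e_i}\})\leq Ce^{-ct}\qquad\text{for all }t\geq0 .$$
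\end{lem}

\begin{proof}
By (F1) and (F2), there are $r_0,c_0,C_0>0$ with the following properties for $r\leq r_0$. We have $\mu_i(B_{4r}(x))\leq C_0r^{m+\e_i}$ for all $x\in M$, and $\mu_i(B_r(x))\geq c_0r^{m+\e_i}$ for $x\in\Sing(u_i)$. Choose $T$ with $C_0e^{-T}<c_0/2$, and put $\sigma:=e^{-T/\e_i}$. For all large $i$,
\begin{equation}\label{onestep}
\mu_i\big(B_{3r}(x)\cap\{d_i<\sigma r\}\big)\leq\tfrac12c_0r^{m+\e_i}\qquad(x\in M,\ r\leq r_0).
\end{equation}
Indeed, a sequence of counterexamples, rescaled to $r=1$, would have an admissible subsequence on $B_4$ with $\mu(B_4)\leq C_0$. This contradicts Proposition \ref{local}, since $\Phi_T(\theta)\leq e^{-T}\theta$.

Let $a(r)$ be $r^{m+\e_i}$ times the largest cardinality of a $2r$-separated subset of $\Sing(u_i)$. The balls of radius $3r$ about such a subset cover $\{d_i<r\}$. The balls of radius $\sigma r$ about a $2\sigma r$-separated subset are disjoint. Therefore
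\begin{equation}\label{cover}
c_0\,a(\sigma r)\leq\mu_i(\{d_i<\sigma r\})\leq\tfrac12c_0\,a(r).
\end{equation}
Since $a(r_0)\leq C$, iteration gives $\mu_i(\{d_i<\sigma^kr_0\})\leq C2^{-k}$. For large $i$ we have $r_0\geq\sigma$, and the lemma follows.
\end{proof}

By \eqref{pw}, we have $|du_i|\leq C\e_i^{-1}d_i^{-1}$. Hence
\begin{align*}
\e_i^2\cS_{p_i}(u_i)=\int_M\e_i\log|du_i|\,d\mu_i&\leq\int_M\e_i\log\frac1{d_i}\,d\mu_i+o(1)\\
&=\int_0^\infty\mu_i(\{d_i<e^{-t/\e_i}\})\,dt+o(1).
\end{align*}
Lemma \ref{tail}, Fatou's lemma and Proposition \ref{local} give
\begin{align*}
\limsup_{i\to\infty}\e_i^2\cS_{p_i}(u_i)&\leq\int_\Sigma\int_0^\infty\Phi_t(\theta)\,dt\,d\cH^m\\
&=\int_\Sigma\Big(\theta-\frac{1-e^{-1}}2\dist(\theta,2\pi\Z)\Big)d\cH^m .
\end{align*}
Since $\frac12(1-e^{-1})>\frac14$, Theorem \ref{main2} follows.\qed

\section{Non-Integer Densities on the Round Sphere}\label{secex}

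For an integer $\kappa\geq1$ and $t\in[0,\infty)$, put
$$\theta_{\kappa,t}:=2\pi\big(\kappa^2(1-e^{-t})+\kappa e^{-t}\big).$$
We have $\theta_{1,t}=2\pi$. For $\kappa\geq2$, the numbers $\theta_{\kappa,t}/2\pi$ fill $[\kappa,\kappa^2)$, and these intervals cover $[2,\infty)$. So it suffices to prove Theorem \ref{main1}(ii) for $\theta=\theta_{\kappa,t}$. Fix $\kappa$ and $t$.

\subsection{Equivariant Minimizers}
Regard $S^n$ as the unit sphere in $\mathbb C\times\mathbb C\times\R^{n-3}$, with coordinates $(z,w,x')$, and let $S^m=\{z=0\}$. Define
$$\ell:=\lceil\e^{-3}e^{t/\e}\rceil,\qquad\gamma_s(z,w,x'):=(e^{i\ell s}z,e^{is}w,x'),$$
so that $\ell^{-\e}\to e^{-t}$ as $p\uparrow2$. Consider the class
$$\mathcal A_p:=\{u\in W^{1,p}(S^n,S^1):u\circ\gamma_s=e^{i\kappa\ell s}u\text{ for all }s\}.$$
It is weakly closed and contains $(z/|z|)^\kappa$. So the $p$-energy has a minimizer $u_p$ in $\mathcal A_p$.

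This minimizer is stationary $p$-harmonic, by the usual symmetric criticality argument. The form $ju_p$ is invariant under the circle of isometries $\gamma_s$. Hence the first variation along $e^{i\tau\psi}u_p$, or along the flow of a vector field $X$, is unchanged when $\psi$ or $X$ is averaged over this circle. The averaged variations preserve $\mathcal A_p$, so both first variations vanish.

Write points with $|z|<1$ as $(z,\sqrt{1-|z|^2}\,\xi)$, with $\xi\in S^m$. On $D_\delta\times S^m$, the round metric agrees with the product metric up to a factor $1+O(\delta^2)$.

\subsection{The Upper Bound}
Let $\xi_1\in\mathbb C$ be the $w$-coordinate of $\xi$, and set
$$q(\xi):=\frac\e\ell\,|\xi_1|\Big(\frac{\xi_1}{|\xi_1|}\Big)^\ell .$$
Then $|q|\leq\e/\ell$, and $q$ is $\e$-Lipschitz. Let $\zeta:=e^{2\pi i/\kappa}$. Let $\chi(|z|)$ be a cutoff equal to $1$ for $|z|\leq\frac14$ and to $0$ for $|z|\geq\frac12$. For small $\e$, the map
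$$v:=\prod_{j=1}^\kappa\frac{z-\zeta^j\chi q(\xi)}{|z-\zeta^j\chi q(\xi)|}$$
belongs to $\mathcal A_p$. Fix $\delta<\frac14$. On $\{|z|\geq\delta\}$, $|dv|$ is bounded uniformly as $p\uparrow2$. On $D_\delta\times S^m$, in the product metric,
$$|dv|\leq(1+\e)Q,\qquad Q:=\sum_{j=1}^\kappa|z-\zeta^jq(\xi)|^{-1}.$$

Fix $\xi$ with $\xi_1\neq0$, and put $a:=|q(\xi)|$, so that $a^\e\to e^{-t}$. Fix a large $R$, and split $\e\int_{D_\delta}Q^pdz$ into three parts.
\begin{itemize}
\item For $|z|\geq Ra$ we have $Q\leq(1+C/R)\kappa/|z|$. This region contributes at most $2\pi\kappa^p(1+C/R)^p(\delta^\e-(Ra)^\e)$.
\item For $|z-\zeta^jq|\leq a/R$ we have $Q\leq(1+C/R)/|z-\zeta^jq|$. These $\kappa$ disks contribute at most $2\pi\kappa(1+C/R)^p(a/R)^\e$.
\item The rest contributes at most $C(R)\,\e$.
\end{itemize}
So $\limsup_{p\uparrow 2}\e\int_{D_\delta}Q^pdz\leq\theta_{\kappa,t}$. These integrals are bounded uniformly in $\xi$. Integrating in $\xi$ and letting $\delta\to0$, we obtain
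\begin{equation}\label{upper}
\limsup_{p\uparrow2}\mu_{u_p}(S^n)\leq\theta_{\kappa,t}\,\cH^m(S^m).
\end{equation}

\subsection{The Lower Bound}
We use the following planar estimate, which is proved in the appendix.

\begin{lem}\label{ball}
Suppose that $U\in W^{1,p}(D_s,S^1)$ has trace in $W^{1,p}(\partial D_s)$, of degree $\kappa\geq1$. Then, for every $\sigma>0$,
$$\int_{D_s}|dU|^p+\sigma\int_{\partial D_s}|\partial_\tau U|^p\geq\frac{2\pi\kappa}\e\Big(\frac\sigma{4\kappa}\Big)^\e,$$
where $\partial_\tau$ is the tangential derivative.
\end{lem}

Let $u=u_p$. Let $\partial_\vartheta$ and $\partial_\varphi$ generate the rotations of $z$ and $w$; their lengths are $|z|$ and $|w|\leq1$. Differentiating the equivariance relation gives $\ell\,ju(\partial_\vartheta)+ju(\partial_\varphi)=\kappa\ell$. Hence, almost everywhere,
\begin{equation}\label{twist}
|ju(\partial_\vartheta)-\kappa|\leq\frac{|du|}\ell,\qquad|du|\geq\frac\kappa{|z|+1/\ell}.
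\end{equation}
Fix $\delta>0$, and put $E(\xi):=\e\int_{D_\delta}|du|^p(z,\xi)\,dz$. We claim that $E(\xi)\geq\theta_{\kappa,t}-o(1)$ for almost every $\xi$, with $o(1)$ independent of $\xi$. We may assume that $E(\xi)\leq2\pi\kappa^2$.

Set $s:=\e^{-2}/\ell$, so that $s\leq\e$ and $s^\e\to e^{-t}$. By \eqref{twist}, the annulus $2s<|z|<\delta$ contributes to $E(\xi)$ at least
$$2\pi\kappa^p(1+\e^2)^{-p}\big(\delta^\e-(2s)^\e\big)\to2\pi\kappa^2(1-e^{-t}).$$
Next, choose a generic radius $s'\in(s,2s)$ with $\int_{\partial D_{s'}}|du|^p\leq C/(\e s)$. The mean of $|du|$ on this circle is at most $C\e^{-1/p}/s$. By \eqref{twist}, the degree of $u(\cdot,\xi)$ on the circle differs from $\kappa$ by at most $C\e^{-1/p}/(s\ell)=C\e^{2-1/p}$. For small $\e$, the degree therefore equals $\kappa$. Lemma \ref{ball} with $\sigma=\e s$ shows that $D_{s'}$ contributes at least
$$(1-o(1))\,2\pi\kappa\Big(\frac{\e s}{4\kappa}\Big)^\e-C\e\to2\pi\kappa e^{-t}.$$
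This proves the claim.

Integrate the claim over open subsets of $S^m$ and let $\delta\to0$. It follows that every weak limit $\mu$ of $\mu_{u_p}$ satisfies $\mu\geq\theta_{\kappa,t}\cH^m\res S^m$. By \eqref{upper}, equality holds. This proves Theorem \ref{main1}(ii).\qed

\section{Integrality for the Min-Max Construction}\label{secmm}

\subsection{The Min-Max Values}
We recall the construction of \cite[Section 7]{St}. Fix a smooth function $F:\R^2\to[0,\infty)$ that is a nondecreasing function of $\dist(y,S^1)$. We take $F(y)=(1-|y|)^2$ when this distance is at most $\frac14$, and $F$ constant when it is at least $\frac12$. For $K\geq1$, let
$$E_{p,K}(u):=\int_M|du|^p+KF(u),\qquad u\in W^{1,p}(M,\R^2).$$
Let $\Gamma_p$ be the set of continuous families $h:\overline D_1\to W^{1,p}(M,\R^2)$ such that $h_y\equiv y$ for $y\in S^1$. Set
$$c_K(p):=\inf_{h\in\Gamma_p}\max_yE_{p,K}(h_y),\qquad c(p):=\lim_{K\to\infty}c_K(p)=\sup_Kc_K(p).$$
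It is proved in \cite[Section 7]{St} that
\begin{equation}\label{width}
c(p)\leq\frac{C(M)}{2-p},\qquad\liminf_{p\uparrow2}\,(2-p)c(p)>0 .
\end{equation}

We also use Wang's compactness theorem \cite{Wang}, in the form stated in \cite[Theorem 7.1]{St}. For fixed $p\in(1,2)$, every sequence of critical points of $E_{p,K}$ with $K\to\infty$ and bounded energy has a subsequence that converges strongly in $W^{1,p}$ to a stationary $p$-harmonic map into $S^1$. We call the limit a \emph{min-max map} if the critical points have energy $c_K(p)$.

To pass the entropy to this limit we need the following estimate, which is proved in the appendix.

\begin{lem}\label{higher}
Let $I\subset[\frac32,2)$ be compact and let $A<\infty$. There are $\gamma,C,K_0>0$ such that, for $p\in I$ and $K\geq K_0$, every critical point $u$ of $E_{p,K}$ with $|u|\leq1$ and $E_{p,K}(u)\leq A$ satisfies
$$\int_M|du|^{p(1+\gamma)}\leq C .$$
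Moreover, $K\int_MF(u)\to0$ as $K\to\infty$, uniformly among such critical points.
\end{lem}

In particular, the min-max maps constructed below have $p$-energy $c(p)$.

\subsection{Differentiating in the Exponent}
Let $D^+$ denote the upper right Dini derivative.

\begin{lem}\label{dini}
For each $K$, the function $c_K$ is locally Lipschitz on $[\frac32,2)$. For each $p\in[\frac32,2)$, there is a critical point $u$ of $E_{p,K}$ with
$$|u|\leq1,\qquad E_{p,K}(u)=c_K(p),\qquad\cS_p(u)\geq D^+c_K(p).$$
\end{lem}

\begin{proof}
We regularize the families by a proximal step. In this proof, constants may depend on $K$ but not on $p$, and we write $E_p=E_{p,K}$. Fix $L>K\sup|D^2F|$. For a measurable map $w:M\to\overline D_1$, let $Rw$ be the minimizer of the strictly convex functional
$$v\mapsto E_p(v)+L\|v-w\|_{L^2}^2 .$$
Projection onto $\overline D_1$ does not increase this functional, so $|Rw|\leq1$. The map $R$ fixes the constant maps into $S^1$, its fixed points are critical for $E_p$, and
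\begin{equation}\label{prox}
E_p(Rw)+L\|Rw-w\|_{L^2}^2\leq E_p(w).
\end{equation}
If $w_k\to w$ in $L^2$, then $Rw_k$ is a minimizing sequence for the functional defining $Rw$. By uniform convexity of $L^p$, it converges to $Rw$ strongly in $W^{1,p}$.

The map $v=Rw$ solves $\dv(|dv|^{p-2}dv)=b$ with $|b|\leq C$. By Caccioppoli's inequality and Gehring's lemma (see \eqref{rh} below), $\int|dv|^{p(1+\gamma)}\leq C$ for some $\gamma>0$ independent of $p$. For $|s|\leq\gamma$, interpolation then shows that $R$ is continuous from $L^2$ to $W^{1,p+s}$. Taylor's formula gives
\begin{equation}\label{taylor}
|E_{p+s}(v)-E_p(v)-s\cS_p(v)|\leq Cs^2,\qquad|\cS_p(v)|\leq C .
\end{equation}

Given $h\in\Gamma_p$, we may project its values onto $\overline D_1$ without increasing the energy. Then $y\mapsto Rh_y$ belongs to $\Gamma_{p+s}$. By \eqref{prox} and \eqref{taylor}, $c_K(p+s)\leq c_K(p)+C|s|$. Hence $c_K$ is locally Lipschitz.

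Now let $s_k\downarrow0$ realize $D^+c_K(p)$. Choose $h^k\in\Gamma_p$, with values in $\overline D_1$, such that $\max_yE_p(h^k_y)\leq c_K(p)+s_k^2$. There is a member $w_k$ of the family $h^k$ for which $v_k:=Rw_k$ satisfies $E_{p+s_k}(v_k)\geq c_K(p+s_k)$. By \eqref{prox} and \eqref{taylor},
\begin{align*}
c_K(p+s_k)&\leq E_p(v_k)+s_k\cS_p(v_k)+Cs_k^2\\
&\leq c_K(p)-L\|v_k-w_k\|_{L^2}^2+s_k\cS_p(v_k)+Cs_k^2 .
\end{align*}
It follows that $E_p(v_k)\to c_K(p)$, that $\|v_k-w_k\|_{L^2}\to0$, and that $\liminf_k\cS_p(v_k)\geq D^+c_K(p)$.

Along a subsequence, $v_k$ and $w_k$ converge in $L^2$ to the same map $u$. Then $v_k=Rw_k\to Ru$ in $W^{1,p+\gamma}$. So $Ru=u$, and both $E_p$ and $\cS_p$ pass to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Let $K$ range over the positive integers, and define
$$s(p):=\limsup_{K\to\infty}D^+c_K(p).$$
By \eqref{width} and Lemmas \ref{higher} and \ref{dini}, the functions $D^+c_K$ are bounded above on each compact subset of $[\frac32,2)$, uniformly for large $K$. Fatou's lemma therefore gives
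\begin{equation}\label{growth}
c(p)-c(p_0)=\lim_{K\to\infty}\int_{p_0}^pD^+c_K\leq\int_{p_0}^ps\qquad(\tfrac32\leq p_0<p<2).
\end{equation}

Fix $p$, and take the critical points of Lemma \ref{dini} along a sequence of $K$ realizing $s(p)$. By Wang's theorem, a subsequence converges strongly in $W^{1,p}$ to a min-max map $u_p$. By Lemma \ref{higher}, the entropies converge and the potential terms vanish. Thus
\begin{equation}\label{mmmap}
\int_M|du_p|^p=c(p),\qquad\cS_p(u_p)\geq s(p).
\end{equation}

Suppose that, for some $\eta\in(0,1)$, we had $s(p)\leq(1-\eta)c(p)/(2-p)$ on an interval $[p_0,2)$. Then \eqref{growth} and Gronwall's inequality would give $c(p)\leq C(2-p)^{\eta-1}$, contradicting \eqref{width}. So there are $p_i\uparrow2$ with
$$s(p_i)\geq\Big(1-\frac1i\Big)\frac{c(p_i)}{2-p_i}.$$
Let $u_i:=u_{p_i}$, and pass to a subsequence for which \eqref{limit} holds. By \eqref{mmmap},
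$$\liminf_{i\to\infty}\e_i^2\cS_{p_i}(u_i)\geq\lim_{i\to\infty}\e_ic(p_i)=\|V\|(M)+\int_M|\bar h|^2 .$$
Comparing with Theorem \ref{main2}, we find that
$$\int_M|\bar h|^2+\frac14\int_{\spt V}\dist(\theta,2\pi\Z)\,d\cH^{n-2}\leq0 .$$
Hence $\bar h=0$, and $W:=\frac1{2\pi}V$ is integral. It is nonzero by \eqref{width}.\qed

\section{Appendix}

\subsection{Proof of Lemma \ref{higher}}
As in \cite{Wang,NVV}, the point is that energy cannot concentrate on a set of non-integer dimension $n-p$. Constants below depend only on $M$, $F$, $I$ and $A$. Put
$$\delta:=K^{-1/p},\qquad e:=|du|^p+KF(u),\qquad\Theta^e(x,r):=r^{p-n}\int_{B_r(x)}e .$$
The map $u$ solves $\dv(|du|^{p-2}du)=b$, where $b=\frac KpDF(u)$ satisfies $|b|\leq C\delta^{-p}$. It is therefore of class $C^1$ \cite{Tol}; we use this only qualitatively.

Since $u$ minimizes the convex functional $v\mapsto\int|dv|^p+p\langle b,v\rangle$, inner variations give
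$$\int e\dv X-p|du|^{p-2}\langle du^*du,\nabla X\rangle=0 .$$
Radial vector fields then show, as usual, that $e^{Cr^2}\Theta^e(x,r)$ is nondecreasing for $r\leq r_0(M)$. In particular $\Theta^e\leq C$. Let $Z:=\{|u|<\frac34\}$, and assume that $K$ is large.

\emph{Step 1: a lower density bound.} We claim that
\begin{equation}\label{clear}
\Theta^e(x,r)\geq c_0>0\qquad\text{for }x\in Z,\ \delta\leq r\leq r_0 .
\end{equation}
On $B_r(x)$, let $\bar u$ be the mean of $u$, and put $w:=|u-\bar u|+(r^p\|b\|_\infty)^{1/(p-1)}$. Then $|b|\leq r^{-p}w^{p-1}$. Test the equation with $\eta^pw^\beta(u-\bar u)$, where $\beta\geq0$ and $\eta$ is a cutoff. This gives
$$\int\eta^pw^\beta|dw|^p\leq C\int(|d\eta|^p+r^{-p}\eta^p)\,w^{\beta+p}.$$
Moser iteration and the Poincar\'e inequality yield
$$\sup_{B_{r/2}(x)}|u-\bar u|\leq C\,\Theta^e(x,r)^{1/p}+C(r/\delta)^{p/(p-1)} .$$
Take $r=\tau\delta$, with $\tau$ fixed so small that the last term is at most $\frac1{32}$. If the first term is also at most $\frac1{32}$, then $|u|\leq\frac78$ on $B_{r/2}(x)$, and the potential term gives $\Theta^e(x,r)\geq c\tau^p$. In either case $\Theta^e(x,\tau\delta)$ is bounded below. Monotonicity now gives \eqref{clear}.

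\emph{Step 2: the size of $Z$.} We claim that there is $\sigma\in(0,1)$ such that
\begin{equation}\label{mars}
\int_{B_{3r}(x)\cap\{\dist(\cdot,Z)<\sigma r\}}e\leq\tfrac12c_0r^{n-p}\qquad\text{whenever }r\leq\sigma\text{ and }\sigma r\geq\delta .
\end{equation}
Otherwise, take counterexamples with $\sigma\to0$ and rescale them to $r=1$. Along a subsequence, the exponents converge to some $p\in I$, the measures $e\,dv$ converge to a measure $\lambda$ on $\R^n$, and the sets $Z$ converge to a closed set $Z_\infty$ with $\lambda(Z_\infty)\geq c_0/2$. The ratio $r^{p-n}\lambda(B_r(x))$ is bounded and nondecreasing in $r$. By \eqref{clear}, its limit as $r\to0$ is positive for $x\in Z_\infty$.

Marstrand's theorem \cite[Theorem 14.10]{Mat} states that if the $s$-density of a Radon measure exists and is positive and finite on a set of positive measure, then $s$ is an integer. As $n-p\notin\Z$, this is a contradiction, and \eqref{mars} follows.

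Given \eqref{clear} and \eqref{mars}, the covering argument \eqref{cover} applies to $Z$ and the measure $e\,dv$. It shows that, for some $\beta>0$, a $2r$-separated subset of $Z$ has at most $Cr^{p-n+\beta}$ points when $\delta\leq r\leq r_0$. Hence
\begin{equation}\label{mink}
\operatorname{Vol}(\{\dist(\cdot,Z)<r\})\leq Cr^{p+\beta}\qquad(\delta\leq r\leq r_0).
\end{equation}

\emph{Step 3: reverse H\"older inequalities.} Let $\alpha:=n/(n+1)$. Suppose first that $v$ is any solution of $\dv(|dv|^{p-2}dv)=b$ with $|v|\leq1$ and $b$ bounded. Test with $\eta^p(v-\bar v)$ and apply the Sobolev--Poincar\'e inequality. We find that $G:=|dv|^p+\|b\|_\infty$ satisfies
\begin{equation}\label{rh}
\fint_{B_r}G\leq C\Big(\fint_{B_{2r}}G^\alpha\Big)^{1/\alpha},
\end{equation}
with $C$ independent of $p\in[\frac32,2]$. By Gehring's lemma \cite[Chapter 6]{Giu}, if \eqref{rh} holds on all sub-balls of a ball $B_{2r}$, then
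$$\fint_{B_r}G^{1+\gamma}\leq C\Big(\fint_{B_{2r}}G\Big)^{1+\gamma}$$
for some uniform $\gamma>0$.

We claim that \eqref{rh} also holds for $G=e$ on balls $B_{2r}$ that miss $Z$. On such a ball, write $u=\rho e^{i\varphi}$ with $\frac34\leq\rho\leq1$. Then
\begin{gather*}
\dv(|du|^{p-2}\rho^2d\varphi)=0,\\
\dv(|du|^{p-2}d\rho)=|du|^{p-2}\rho|d\varphi|^2+\tfrac{2K}p(\rho-1).
\end{gather*}
Test these equations with $\eta^p(\varphi-\bar\varphi)$ and $\eta^p(\rho-\bar\rho)$, where bars denote means over $B_{2r}$. The term $|du|^{p-2}\rho|d\varphi|^2$ in the second equation is controlled by the first. Also $2(\rho-1)(\rho-\bar\rho)\geq(1-\rho)^2-(1-\bar\rho)^2$. After Young's inequality we obtain
$$\fint_{B_r}e\leq Cr^{-p}\fint_{B_{2r}}\big(|\varphi-\bar\varphi|^p+|\rho-\bar\rho|^p\big)+CK(1-\bar\rho)^2 .$$
Since $K(1-\bar\rho)^2\leq(\fint_{B_{2r}}e^{1/2})^2$ and $\alpha\geq\frac12$, the claim follows from the Sobolev--Poincar\'e inequality.

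\emph{Step 4: conclusion.} Let $r(x):=\min\{r_0,\max\{\delta,\dist(x,Z)\}\}$. Apply Step 3 on $B_{r(x)}(x)$, using the first form of \eqref{rh} if $r(x)=\delta$ and the second form otherwise. As $\Theta^e\leq C$, we get
$$\fint_{B_{r(x)/4}(x)}|du|^{p(1+\gamma)}\leq Cr(x)^{-p(1+\gamma)} .$$
The function $r(x)$ is $1$-Lipschitz, so integration in $x$ gives
$$\int_M|du|^{p(1+\gamma)}\leq C\int_Mr(x)^{-p(1+\gamma)} .$$
By \eqref{mink}, the right side is bounded once we decrease $\gamma$ so that $2\gamma<\beta$.

For the last assertion, \eqref{mink} gives $K\int_ZF(u)\leq C\delta^\beta$. Testing the equation with $(1-|u|^2)u$ gives
$$K\int_{M\setminus Z}F(u)\leq C\int_M|du|^p(1-|u|^2).$$
The right side tends to zero by the higher integrability just proved, since $|u|\leq1$ and $\int F(u)\leq A/K$.\qed

\subsection{Proof of Lemma \ref{ball}}
We use the ball construction of Jerrard \cite{Jer}; see also \cite{San}. Extend $U$ outside $D_s$ as a $0$-homogeneous map. Its energy on $D_{s+\sigma}$ is at most the left side of the desired inequality. By mollification and projection from a generic point, as in \cite{BZ}, we may assume that $U$ is smooth outside a finite set. Since the extension is continuous for $|z|\geq s$, we may take this set in $D_{s+\sigma/2}$, with total degree $\kappa$.

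Put $\Lambda(\lambda):=2\pi\lambda^\e/\e$, and note that $\Lambda(\lambda)/\lambda$ is decreasing. On a circle of radius $r$ where $U$ has degree $d$, H\"older's inequality gives $\int|dU|^p\geq2\pi|d|^pr^{1-p}$. So an annulus with radii $\lambda|d|<\lambda'|d|$ and degree $d$ has energy at least $|d|(\Lambda(\lambda')-\Lambda(\lambda))$.

We construct, for increasing $\lambda$, disjoint disks $D^j$ that cover the singular points of nonzero degree. Their radii $r_j$ and degrees $d_j$ will satisfy
$$r_j\geq\lambda|d_j|,\qquad\int_{D^j}|dU|^p\geq r_j\frac{\Lambda(\lambda)}\lambda .$$
For small $\lambda$, take the disks of radius $\lambda|d_j|$ about those singular points. As $\lambda$ increases, dilate the disks with $r_j=\lambda|d_j|$ so as to keep this equality. Whenever two disks meet, replace them by a disk containing both, whose radius is the sum of their radii. Both properties are preserved.

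Stop when $\sum r_j=\sigma/4$. Each disk contains a singular point, so all the disks lie in $D_{s+\sigma}$. Also $\lambda\kappa\leq\sum r_j=\sigma/4$. The energy is therefore at least
$$\frac\sigma4\cdot\frac{\Lambda(\lambda)}\lambda\geq\kappa\,\Lambda\Big(\frac\sigma{4\kappa}\Big),$$
as required.\qed

\end{document}
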